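\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Cone}{C1}
\newtheorem*{Ctwo}{C2}
\newtheorem*{Main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Curvature pinching and the falling of macroscopic dimension}
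\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a closed $n$--manifold has sectional curvature at most $1$
and scalar curvature greater than $k(k-1)$, then its universal covering has
rational macroscopic dimension at most $n-k-1$. This is sharp for all
$1\le k<n$, and nothing is assumed about spin or the fundamental group. The
main step is a theorem of Eells--Sampson type in which the domain has only a
scalar curvature bound.
\end{abstract}

\maketitle

\section{Introduction}

Macroscopic dimension was introduced by Gromov \cite{G1}. We take its
cohomological version from Dranishnikov \cite[Definition 2.5]{D}.

\begin{defn}
Let $V$ be a proper metric space. We write $\dim_{\mc}V\le m$ if $V$ has a
proper continuous map to an $m$--dimensional polyhedron with fibers of
uniformly bounded diameter. For $A\subset V$ let $A_b$ be the open
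$b$--neighborhood of $A$ in the Kuratowski embedding $V\subset L^\infty(V)$.
We write $\dim^{\Q}_{\mc}V\le m$ if there is $b$ such that, for all $i\ge m$
and all compact $A\subset B\subset V$, every \v Cech class in $H^i(A;\Q)$
which extends to $A_b$ also extends to $B$.
\end{defn}

One always has $\dim^{\Q}_{\mc}\le\dim_{\mc}$ \cite{D}. Below, $M$ is a closed
Riemannian $n$--manifold and its coverings carry the lifted metric.
Bolotov \cite{B} showed that $\dim_{\mc}\widetilde M$ can equal $n-1$, so that
topology alone does not make the dimension fall any further. Gromov \cite{G1}
conjectured that curvature does.

\begin{Cone}
If $\Sc_M>0$, then $\dim_{\mc}\widetilde M\le n-2$.
\end{Cone}

This was recently proved in the OpenAI preprint \cite{O1}. The next problem is
to find how much curvature forces each further unit of the fall. The product
$S^k\times T^{n-k}$ has $\sec\le1$ and $\Sc=k(k-1)$, and both macroscopic
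dimensions of its universal covering equal $n-k$. It suggests the following
statement, in which $1\le k<n$.

\begin{Ctwo}
If $\sec_M\le1$ and $\Sc_M>k(k-1)$, then $\dim_{\mc}\widetilde M\le n-k-1$.
\end{Ctwo}

For $k=1$ this is C1, by scaling, and for $k=n-1$ it follows from Myers'
theorem. Labbi \cite{La} proposed a conjecture of the same shape, with a
pointwise hypothesis on the curvature operator. Gromov \cite{G2} studied the
ratio $\inf\Sc/\sup\sec$ and the injectivity radius of manifolds mapped to
nonpositively curved ones, and obtained bounds in special cases under spin and
dimension restrictions. The hypothesis of C2 implies positive
$(n-k)$--intermediate curvature, which Brendle, Hirsch and Johne \cite{BHJ}
excluded on products $Y^k\times T^{n-k}$ for $n\le7$. That approach cannot
work in general: Xu \cite{X} found such metrics on $S^k\times T^{n-k}$
whenever $(k-2)(n-k-2)>2$.

In this paper we prove C2 for $\dim^{\Q}_{\mc}$, for all $n$ and $k$ and all
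fundamental groups. We also show that in every dimension, and for every closed
$Y^k$, a metric on $Y^k\times T^{n-k}$ with $\sec\le1$ has $\min\Sc\le k(k-1)$.
We do not prove C2 for $\dim_{\mc}$ itself; see Remark~\ref{rem:framed}.

The proof rests on a contraction theorem for maps, Theorem~\ref{thm:contract}.
It has the following consequence (Corollary~\ref{cor:skeleton}). If $F^k$ and
$N$ are closed, $k\ge3$, $\sec_N\le1$, and $f\colon F\to N$ satisfies
$\Sc_F>(k-1)|df|^2$, then $f$ deforms into the $(k-2)$--skeleton of $N$. Here
$N$ may have any dimension. The case $N=S^k$ contains the inequality of
Llarull \cite{Ll} for distance-nonincreasing maps, whose non-spin version is
proved in \cite{WWXZ}.

Several tools are borrowed. Stretching a metric along a function while fixing
a measure, and paying for it by the decrease of a trace, is the method of
\cite{O1,O2}. Lemmas \ref{lem:formula}, \ref{lem:solve} and \ref{lem:many} are
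variants of results there, and we prove the forms we need.
Section~\ref{sec:contract} uses the Bochner formula of Eells and
Sampson \cite{ES}, in a discrete analogue of the coupled flow of \cite{Mu}
without its Ricci term. Section~\ref{sec:cycles} is the descent of Schoen and
Yau \cite{SY} with $\mu$--bubbles \cite{G3,CL}. The idea of sending their
singularities to infinity by a superharmonic function comes from
\cite{BHHSZ,BW}.

\subsection*{Weighted scalar curvature and stretching along a function}

Let $(F,g)$ be a Riemannian manifold without boundary, not necessarily
connected. For a smooth measure $\mu=e^\phi dv_g$ put
\[
S(g,\mu)=\Sc_g-2\Delta\phi-|d\phi|^2 .
\]
Divergences are taken with respect to $\mu$, and $\Delta_\mu=\dv\nabla$. Norms
of tensors are Hilbert--Schmidt norms. A continuous function is \emph{proper}
if it tends to $+\infty$ at infinity; on a closed manifold this is no
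condition. For a continuous function $P$ we write $g\succeq P$ if
\[
\int(4|d\psi|^2+\Sc_g\psi^2)\,dv_g\ge\int P\psi^2dv_g
\qquad\text{for all }\psi\in C_c^\infty(F).
\]
Replacing $(\Sc_g,dv_g)$ by $(S(g,\mu),\mu)$ gives an equivalent condition, by
the substitution $\psi\mapsto e^{\phi/2}\psi$. Integration by parts then shows
that, for any vector field $Y$,
\begin{equation}\label{eq:Y}
g\succeq S(g,\mu)-2\dv Y-|Y|^2 .
\end{equation}
Conversely, if $g\succeq P$ and $\eta>0$, then $S(g,\mu)\ge P-\eta$ for some
$\mu$. Indeed, choose a smooth $P'$ between $P-\eta$ and $P$, and a positive
supersolution $v$ of $-4\Delta+\Sc_g-P'$ \cite{FS}, and take $\mu=v^2dv_g$.

Given smooth functions $u$ and $b>0$, set
\[
\hat g=g+b^2du^2,\qquad s=|du|_g,\qquad \tan\vartheta=bs,\qquad
X=b\cos\vartheta\,\nabla u .
\]
Then $|X|=\sin\vartheta$, $\hat g^{-1}=g^{-1}-X\otimes X$ and
$|du|_{\hat g}=s\cos\vartheta\le1/b$. Define $Q$ by
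\[
S(\hat g,\mu)=S(g,\mu)+\cD(X)+Q,\qquad \cD(X)=(\dv X)^2+2X(\dv X).
\]

\begin{lem}\label{lem:formula}
Let $\nu=\nabla u/s$, $G=|\nabla^2u|$ and $e=s|d\log b|$.
\begin{enumerate}
\item[(a)] If $b=b(s)$ with $0\le s^2b'\le2$, then $Q\ge0$, and
$Q\ge(\nu\vartheta)^2$ where $s>0$.
\item[(b)] In general,
$Q\ge b^2\cos^2\vartheta\,\big(G^2-4Ge-\sin^2\vartheta\,(G+e)^2\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
Where $s>0$, write $g=s^{-2}du^2+g_u$ and $\mu=\mu_u\,du$. Let $A$ be the
second fundamental form of the levels, and let $\top$ denote the component
tangent to them. The Gauss equation and the variation of mean curvature give
\[
S(g,\mu)=S(g_u,\mu_u)-|A|^2-|\nabla^\top\log s|^2-\cD(\nu).
\]
Passing to $\hat g$ preserves $g_u$ and $\mu_u$, and multiplies $A$, $s$ and
$\nu$ by $\cos\vartheta$. Direct expansion gives
$\cD(\nu\cos\vartheta)+\cD(\nu\sin\vartheta)=\cD(\nu)-(\nu\vartheta)^2$. With
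$\xi=\nabla\log(bs)$ we obtain
\[
Q=\sin^2\vartheta\,\big(|A|^2+2\la\nabla^\top\log s,\xi^\top\ra
-\sin^2\vartheta\,|\xi^\top|^2\big)+(\nu\vartheta)^2,\qquad
\nabla\vartheta=\sin\vartheta\cos\vartheta\,\xi .
\]
In case (a), $\xi=(1+sb'/b)\nabla\log s$ and
$0\le\sin^2\vartheta\,(1+sb'/b)\le1+s^2b'/2\le2$, so the bracket is
nonnegative. For (b) use $s\xi=\nabla s+s\nabla\log b$ and
$G^2=s^2|A|^2+2|\nabla^\top s|^2+(\nu s)^2$. The inequalities extend by
continuity, since $Q=G=0$ in the interior of $\{s=0\}$.
\end{proof}

A \emph{law} is a positive function $b(x,s)$ which is nondecreasing in $s$,
equals a constant for $s\ge s_*$, and makes $b(x,|\xi|)$ smooth on $T^*F$. A
\emph{pressure} of radius $\rho$, where $\rho>0$ is smooth on $F$, is a smooth
function $p(x,w,t)$ of $x\in F$, $|w|<\rho(x)$ and $t\in[0,1]$ such that
$p_w>0$, and $p\to\pm\infty$ locally uniformly as $w\to\pm\rho$.

\begin{lem}\label{lem:solve}
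For every law, pressure and smooth function $f$ there is a smooth $u=f+w$ with
$|w|<\rho$ such that, with $b=b(x,|du|)$,
\[
\dv X=p(x,w,|X|^2).
\]
\end{lem}

\begin{proof}
The equation is elliptic, because $\sin\vartheta$ increases with $s$. We first
estimate a solution on a compact set. Let $0\le\zeta\le1$ be a defining
function of a compact smooth domain, equal to $1$ on that set. The field $X$
built from $v=f+\rho-\log\zeta$ extends smoothly to the boundary of the
domain, so its divergence is bounded. At a maximum of $u-v$ this bounds $p$
from above. Hence $u-v$ has a negative upper bound independent of the
solution. Arguing likewise from below, we see that locally $w$ stays away from
$\pm\rho$.

Next let $m$ be the maximum of $\zeta/\cos\vartheta$. If $s>s_*$ at the maximum
point, then nearby the graph of $bu$ in $F\times\R$ has weighted mean
curvature $p$. Vertical translation shows that $\omega=\cos\vartheta$ satisfies
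\[
\Delta\omega+\la B,\nabla\omega\ra+(|A|^2+B')\omega=-p_w/b
\]
on the graph, where now $A$ is the second fundamental form of the graph, and
$B$, $B'$ and $\Delta\zeta$ are locally bounded. Since $\zeta/m$ touches
$\omega$ from below, the left side is at least $-C/m$ at that point. This
bounds $m$, and hence $du$. Higher estimates follow from the theories of
De Giorgi--Nash and Schauder \cite{GT}.

If $F$ is closed, join $p$ linearly to the pressure
$\dv X_f+\tan(\pi w/2\rho)$, where $X_f$ is built from $f$. For the latter,
$u=f$ is a solution. The linearizations are invertible because $p_w>0$, so the
continuity method applies. For general $F$, extend the data from larger and
larger compact domains to closed manifolds by doubling, solve there, and pass
to a limit using the local estimates.
\end{proof}

\section{The contraction of a map}\label{sec:contract}

Fix a closed manifold $N$ with $\sec_N\le1$, an integer $k\ge1$, and numbers
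$c>k-1$, $s_0\ge1$ and $\eps>0$.

\begin{thm}\label{thm:contract}
There is $R=R(N,k,c,s_0,\eps)$ with the following property. Let $(F,g)$ be
complete, of dimension at most $k$, and let $f\colon F\to N$ be smooth with
\[
|df|\le s_0,\qquad g\succeq c|df|^2+P,
\]
where $P\ge\eps$ is proper. Then for every $\delta>0$ there are a metric
$g'\ge g$ and a smooth map $f'\colon F\to N$ with
\[
|df'|_{g'}\le\delta,\qquad g'\succeq P/2 .
\]
The maps $f$ and $f'$ are joined by a homotopy whose tracks have length at
most $R$, tending to $0$ at infinity.
\end{thm}

We imitate the harmonic map heat flow of $f$ coupled with the growth of $g$ in
the direction $f^*g_N$. Each time step solves one scalar equation for each
Euclidean coordinate of $f$ and then projects back to $N$. The length of a
step does not depend on the geometry of $F$. The coefficient of the energy
will rise slowly with $|df|$, from $c$ to a large number $K$. Thus the sharp
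estimate is needed only where the gradient is bounded, and there the equations
are almost linear.

Embed $N$ isometrically in $\R^D$, with second fundamental form $\mathrm{II}$
and nearest point projection $\pi$. For a map $U\colon F\to\R^D$ close to $N$,
put
\[
f'=\pi\circ U,\qquad z=U-f',\qquad I=\mathrm{II}(df',df'),
\]
and let $Z$ be the part of $dU$ normal to $N$ at $f'$. Then
$dU-Z=(1-A_z)df'$, where $A_z$ is the shape operator. Fix $\rho_0$ with
$2\sqrt D\rho_0\le1$, so small that for $|z|\le\sqrt D\rho_0$ we have
$\|d\pi\|\le2$ and
\begin{equation}\label{eq:proj}
\begin{gathered}
\big||df'|^2-|dU|^2+|Z|^2-2\la z,\tr I\ra\big|\le C|z|^2|dU|^2,\\
|dU-df'|\le|Z|+C|z||dU|,\qquad |I|+|\tr I|\le C|df'|^2 .
\end{gathered}
\end{equation}
In this section $C$ denotes constants depending only on $N$ and $k$.

We choose in turn a small $\delta_0$, a large $K$, a small $\eps_1$ and a small
$\beta$. Each depends only on $N,k,c$ and the preceding ones, and the
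requirements appear in the proof below. A \emph{profile} is a smooth
nondecreasing function $\alpha\colon[0,\infty)\to[c,K]$ which is constant on
$[0,2s_0]$, equals $K$ on $[s_1,\infty)$, and satisfies $r\alpha'(r)\le\beta$.
Here $s_1$ is fixed so large that a profile with $\alpha(0)=c$ exists. Put
\[
\Phi(r)=\int_0^r2t\,\alpha(t)\,dt,\qquad
L_\tau=\frac{4\sqrt D}{K\sqrt\tau}.
\]
Fix a cutoff $0\le\chi_1\le1$ supported in $(s_0,2s_1)$ and equal to $1$ on
$[3s_0/2,s_1]$. For a function $\sigma\ge0$ with $\sigma^2$ smooth, set
\[
q=\big|\sigma-|df|\big|,\qquad J=\chi_1(\sigma)|d\sigma|^2,\qquad
E(g,f,\sigma)=\Phi(|df|)+\eps_1q^2+\eps_1\tau J .
\]

\begin{lem}\label{lem:step}
There are $\tau_0,C_1>0$, depending only on the constants above, such that the
following holds. Let $(F,g)$ be complete of dimension at most $k$, let $P>0$
be proper, let $\tau>0$ and $0<\theta<1$, and suppose $|df|\le L_\tau$.
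\begin{enumerate}
\item[(i)] If $g\succeq K|df|^2+P$, then there are $g'$ and $f'$ with
$g'\succeq K|df'|_{g'}^2+(1-\theta)P$.
\item[(ii)] If $\tau\le\tau_0$ and $g\succeq E(g,f,\sigma)+P$ for some profile,
then there are $g'$, $f'$ and $\sigma'$ such that, for the same profile,
\[
g'\succeq E(g',f',\sigma')+\eps_1\tau|df'|_{g'}^4+(1-\theta)P-C_1\tau^{3/2}.
\]
\end{enumerate}
In both cases $g'\ge g$ and $|df'|_{g'}\le L_\tau/2$, and $f'$ is homotopic to
$f$ with tracks of length at most $1$, tending to $0$ at infinity.
\end{lem}

\begin{proof}
\emph{The construction.} Fix a smooth odd nondecreasing $h_0$ on $(-1,1)$ which
vanishes on $[-\frac12,\frac12]$ and equals $1/(1-t)$ near $1$. Choose $C_0$
with $2h_0'+|h_0|\le\frac14C_0(1+h_0^2)$. We use the pressure
\[
p=w/\sqrt\tau+h,\qquad h=\Lambda h_0(w/\rho),\qquad \Lambda=C_0L_\tau/\rho .
\]
Here $\rho\le\rho_0$ equals $\rho_0$ on a large compact set and then tends to
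$0$ at infinity, so slowly that $|d\rho|\le L_\tau$, and
$D\Lambda^2\le\theta P$ wherever $\rho<\rho_0$. This is possible because $g$ is
complete and $P$ is proper. If Lemma~\ref{lem:solve} is applied to a coordinate
of $f$, in any metric larger than $g$, then $X(w)\ge-L_\tau$, since
$X(u)\ge0$ and $|X|\le1$. So $X(h)\ge-\frac14(\Lambda^2+h^2)$, and
\begin{equation}\label{eq:barrier}
\cD(X)\ge\frac{w^2}\tau+\frac{h^2}2+\frac{2X(w)}{\sqrt\tau}
-\frac{\Lambda^2}2\,\mathbf 1_{\{|w|\ge\rho/2\}} .
\end{equation}
Where $\rho=\rho_0$, the last term is at least $-\delta_0w^2/\tau$, since $K$
is large.

In case (i) use the constant law $\sqrt\tau K$. In case (ii) use the law
\[
\sqrt\tau\,\alpha\big(m(\sigma(x),s)\big),\qquad
m(\sigma,s)=\sigma\zeta(s/\sigma),\quad m(0,s)=s/3,
\]
where $\zeta$ is smooth and convex, $\zeta=1$ on $[0,2]$, and $\zeta(t)=t/3$
for $t\ge4$. Both partial derivatives of $m$ lie in $[0,1]$, and
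\[
\max(\sigma,s/3)\le m\le\max(4\sigma/3,s/3).
\]
In particular this law equals $\sqrt\tau K$ for $s\ge3s_1$.

Write $E=K|df|^2$ in case (i), and choose $\mu$ with
$S(g,\mu)\ge E+(1-\theta/2)P$. Starting from $g_0=g$, apply
Lemma~\ref{lem:solve} to the coordinate $f_j$ in the metric $g_{j-1}$, for
$j=1,\dots,D$. We obtain $u_j=f_j+w_j$, $X_j$, $h_j$, $Q_j$, and
\[
g_j=g_{j-1}+\tau a_j^2du_j^2,\qquad c\le a_j\le K .
\]
Put $g'=g_D$, $U=(u_j)$, $w=(w_j)$, $h=(h_j)$, $f'=\pi\circ U$ and
$\sigma'=|dU|_{g'}$. Note that $|z|\le|w|$. The required homotopy is
$\pi(f+tw)$. Summing \eqref{eq:barrier} gives
\begin{equation}\label{eq:sum}
S(g',\mu)\ge E+(1-\theta)P+(1-\delta_0)\frac{|w|^2}\tau+\frac{|h|^2}2
+\sum_jQ_j+\sum_j\frac{2X_j(w_j)}{\sqrt\tau}.
\end{equation}
Let $\bar s_j=|du_j|_{g_{j-1}}$, $t_j=|du_j|_{g_j}$ and $r_j=|df_j|_g$. Then
$\sigma'\le|t|$, and $t_j\le1/(K\sqrt\tau)$, provided $\tau_0$ is small in
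case (ii). So $|df'|_{g'}\le L_\tau/2$. Since $|X_j|=\sqrt\tau a_jt_j$ and
$\bar s_j-t_j\ge\frac12\tau a_j^2t_j^3$, we have
\begin{equation}\label{eq:crude}
2X_j(w_j)/\sqrt\tau\ge2a_jt_j(t_j-r_j)+\tau a_j^3t_j^4 .
\end{equation}

\emph{Proof of (i).} Here $Q_j\ge0$, and the right sides of \eqref{eq:crude}
add up to at least $K\sigma'^2-K|df|^2+\tau K^3\sigma'^4/D$. By
\eqref{eq:proj},
\[
K|df'|_{g'}^2\le K\sigma'^2+CK|w|\sigma'^2
\le K\sigma'^2+\frac{|w|^2}{2\tau}+C^2\tau K^2\sigma'^4 .
\]
As $K$ is large, (i) follows from \eqref{eq:sum}.

\emph{Two estimates for (ii).} From now on, the constants in $O(\cdot)$ may
depend on everything fixed before the lemma, but not on $\tau$, $F$, $g$,
$\mu$, $f$ or $\sigma$. Let $s_2=3\sqrt Ds_1$, and let $G_j$ be the norm of the
Hessian of $u_j$ in $g_{j-1}$. The law depends on $\sigma$ only where
$3s_0/2\le\sigma\le s_1$, so
\begin{equation}\label{eq:da}
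\bar s_j|da_j|\le3\beta(G_j+\sqrt J).
\end{equation}
If $\bar s_j>3s_1$, then $a_j$ is locally constant and $Q_j\ge0$. If
$\bar s_j\le2s_2$, then $\sin^2\vartheta_j=O(\tau)$. For small $\beta$ and
$\tau_0$, Lemma~\ref{lem:formula}(b) and \eqref{eq:da} then give
\begin{equation}\label{eq:Q}
Q_j\ge(1-\delta_0)\tau a_j^2G_j^2-\eps_1\tau J/(2D).
\end{equation}

For the second estimate let $\mathbf t_j,\mathbf r_j$ be vectors in a Euclidean
space, with $|\mathbf r|=|df|$. Assume that for each $j$ either
$0.9\,\bar s_j\le|\mathbf t_j|\le1.1\,\bar s_j$, or both $\bar s_j$ and
$|\mathbf t_j|$ are at least $3s_1$. We claim that
\[
\big|a_j-\alpha(|\mathbf t|)\big|\,|\mathbf t_j|
\le4\beta\big||\mathbf t|-\sigma\big| .
\]
In the second alternative the left side vanishes. In the first, let
$m=m(\sigma,\bar s_j)$. Then $|\mathbf t_j|\le4\min(m,|\mathbf t|)$, so
$r\alpha'\le\beta$ bounds the left side by $4\beta|m-|\mathbf t||$. Finally,
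$m=\sigma$ if $\bar s_j\le2\sigma$, and $\sigma\le m\le|\mathbf t|$ otherwise.
This proves the claim. Now $\Phi(|\mathbf t|)-c|\mathbf t|^2$ is convex in
$\mathbf t$, and $||\mathbf t|-\sigma|\le|\mathbf t-\mathbf r|+q$. For small
$\beta$ it follows that
\begin{equation}\label{eq:convex}
\sum_j2a_j\la\mathbf t_j,\mathbf t_j-\mathbf r_j\ra\ge
\Phi(|\mathbf t|)-\Phi(|df|)+\frac c2|\mathbf t-\mathbf r|^2
-\frac{\eps_1}2q^2 .
\end{equation}

Fix a cutoff $0\le\chi\le1$, equal to $1$ on $[0,s_1]$ and supported in
$[0,s_2)$. In the metric $g'$, with an orthonormal frame $e_i$, define
\[
a=\alpha(\sigma'),\qquad Y_0=\sum_{i,l}\la Z(e_l),I(e_i,e_l)\ra e_i,\qquad
Y=(1-2\delta_0)\tau\chi(\sigma')a^2Y_0 .
\]
By \eqref{eq:Y} it suffices to prove at every point that
\begin{equation}\label{eq:goal}
S(g',\mu)-2\dv Y-|Y|^2-E(g',f',\sigma')-(1-\theta)P
\ge\eps_1\tau|df'|^4-C_1\tau^{3/2}.
\end{equation}

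\emph{Points where $\sigma'\ge s_2$.} Here $Y$ vanishes nearby and
$\chi_1(\sigma')=0$. The largest $t_j$ is at least
$\sigma'/\sqrt D\ge3s_1$, and for this index $a_j=K$. For small $\tau_0$,
\eqref{eq:convex} applies to the numbers $t_j,r_j$. Together with
\eqref{eq:sum}, \eqref{eq:crude} and \eqref{eq:Q}, it gives
\[
S(g',\mu)-(1-\theta)P\ge\Phi(\sigma')+\frac{|w|^2}{2\tau}
+\frac{\tau K^3\sigma'^4}{D^2}.
\]
By \eqref{eq:proj},
$E(g',f',\sigma')\le\Phi(\sigma')-(c-2\eps_1)|Z|^2+CK|w|\sigma'^2$. Now
\eqref{eq:goal} follows as in (i).

\emph{Points where $\sigma'<s_2$.} Here $g'-g\le\tau K^2s_2^2g'$. So all the
metrics $g_j$ agree up to a factor $1+O(\tau)$, and $\bar s_j\le2s_2$. By
\eqref{eq:da}, their connections differ by $O(\tau(\sum G_j+\sqrt J))$. Let
$G=|\nabla^2U|$, computed in $g'$, and put
\[
\cR=|w|^2/\tau+|h|^2+\tau G^2+\tau J+|dw|^2+|Z|^2+q^2 .
\]
We write $\approx$, $\gtrsim$ and $\lesssim$ for relations that hold up to
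$O(\sqrt\tau\,\cR+\tau^{3/2})$. Two preliminary bounds are needed:
\begin{equation}\label{eq:prelim}
|a_j-a|=O(\sqrt{\cR}+\tau),\qquad \sqrt\tau\,|\Delta_\mu U|=O(\sqrt{\cR}).
\end{equation}
The first is trivial unless $|dw|+q<1/4$. In that case
$\bar s_j,\sigma'\le\sigma+1/2$. If $\sigma\le1$, then $a_j=a=\alpha(0)$. If
$\sigma>1$, then $a_j=\alpha(\sigma)$ and
$|\sigma-\sigma'|\le q+|dw|+O(\tau)$. For the second, take the divergence of
\[
\sqrt\tau\,\nabla^{g'}u_j=\frac{X_j}{a_j\cos\vartheta_j}
-\sqrt\tau\sum_{i\ge j}X_i(u_j)X_i ,
\]
and use $\dv X_i=w_i/\sqrt\tau+h_i$ and \eqref{eq:da}.

We now estimate the terms of \eqref{eq:goal}. Let $\gamma=f'^*g_N$. By
\eqref{eq:proj} and \eqref{eq:prelim},
\[
|dU|_g^2-\sigma'^2=\sum_{i,j}X_i(u_j)^2\approx\tau a^2|\gamma|^2 .
\]
Also $X_j(w_j)/\sqrt\tau=a_j\la du_j,dw_j\ra_g+O(\tau|dw|)$. Applying
\eqref{eq:convex} to the covectors $du_j,df_j$ in the metric $g$, we obtain
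\begin{equation}\label{eq:1}
\sum_j\frac{2X_j(w_j)}{\sqrt\tau}\gtrsim
\Phi(\sigma')-\Phi(|df|)+\tau a^3|\gamma|^2+\frac c2|dw|^2-\frac{\eps_1}2q^2 .
\end{equation}
By \eqref{eq:proj},
$\Phi(|df'|)\le\Phi(\sigma')-c|Z|^2+2a\la z,\tr I\ra+O(|z|^2+|z||Z|)$. Since
$|d\sigma'|\le G$, this gives
\begin{equation}\label{eq:2}
E(g',f',\sigma')\lesssim\Phi(\sigma')-(c-2\eps_1)|Z|^2+\eps_1\tau G^2
+(1-2\delta_0)\frac{|w|^2}\tau+\frac{\tau a^2|\tr I|^2}{1-2\delta_0}.
\end{equation}
The normal part of $\nabla Z$ is $(\nabla^2U)^\perp-\mathrm{II}(df',dU-Z)$.
Moreover, $I$ is a quadratic expression in $dU$ whose coefficients are smooth
functions of $U$. Hence
\[
\dv Y_0=\la\nabla^2U,I\ra-|I|^2+O\big(|z|+|Z|(1+G+|\Delta_\mu U|)\big).
\]
As $|Y_0|=O(|Z|)$, we find $|Y|^2\approx0$ and
$\dv Y\approx(1-2\delta_0)\tau\chi a^2(\la\nabla^2U,I\ra-|I|^2)$. Combine this
with \eqref{eq:Q}, \eqref{eq:prelim} and the inequalities
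$|\nabla^2u_j|^2\ge2\la\nabla^2u_j,I_j\ra-|I_j|^2$ for the coordinates $I_j$ of
$I$. The result is
\begin{equation}\label{eq:3}
\sum_jQ_j-2\dv Y-|Y|^2\gtrsim
(1-2\delta_0)\tau\chi a^2|I|^2+\delta_0c^2\tau G^2-\frac{\eps_1}2\tau J .
\end{equation}
Insert \eqref{eq:1}--\eqref{eq:3} into \eqref{eq:sum}. Since $\eps_1$ is small,
the left side of \eqref{eq:goal} is
\[
\gtrsim\ \frac{\eps_1}2\cR+\tau a^2\Big(a|\gamma|^2+(1-2\delta_0)\chi|I|^2
-\frac{|\tr I|^2}{1-2\delta_0}\Big).
\]
The form $\gamma$ has rank at most $k$, so $|df'|^4\le k|\gamma|^2$. The Gauss
equation and $\sec_N\le1$ give
\[
|\tr I|^2-|I|^2\le|df'|^4-|\gamma|^2\le(k-1)|\gamma|^2 .
\]
If $\chi=1$, the bracket is therefore at least $\frac{c-k+1}{2k}|df'|^4$, since
$a\ge c$ and $\delta_0$ is small. If $\chi<1$, the same bound holds because
$a=K$. Finally, for small $\tau_0$ the term $\eps_1\cR/2$ absorbs
$O(\sqrt\tau\,\cR)$. This proves \eqref{eq:goal}.
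\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contract}]
Take a profile with $\alpha(0)=c$ and start with $\sigma=|df|$. Then $J=0$ and
$E=c|df|^2$. Apply Lemma~\ref{lem:step}(ii) $\ell$ times, with $\tau=T/\ell$.
After the $i$th step change the profile to $(1-i/\ell)\alpha+(i/\ell)K$. This
increases $E$ by at most
\[
\frac{K|df'|^2}\ell\le\eps_1\tau|df'|^4+\frac{K^2}{4\eps_1\tau\ell^2}.
\]
The constant losses thus add up to at most $K^2/(4\eps_1T)+C_1T\sqrt\tau$.
Choose $T$ and then $\ell$ so large that this is less than $\eps/8$,
$\tau\le\tau_0$ and $L_\tau\ge s_0$. With $\theta$ small, we arrive at data,
again denoted $(g,f)$, such that
\[
g\succeq K|df|^2+\tfrac34P,\qquad |df|\le L_\tau .
\]
Since $L_{4\tau}=L_\tau/2$, we may now apply Lemma~\ref{lem:step}(i) with
$\tau,4\tau,16\tau,\dots$, losing at most $P/12$ in all. We stop when the
current $\tau$ satisfies
\[
D\big(2L_\tau/\sqrt\tau+C_0^2L_\tau^2/\rho_0^2\big)\le\eps/12 .
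\]
Finally, perform the construction once more, with this $\tau$, a small
$\theta$, and the constant law $2\sqrt D/\delta$. By \eqref{eq:barrier} and
$Q_j\ge0$, the loss is at most $P/6$. The new map has $|df'|_{g'}\le\delta$.
The number of steps depends only on $N,k,c,s_0,\eps$, and we take it for $R$.
\end{proof}

The next statement is not used later. It is the only place where we rely on
the width theorem.

\begin{cor}\label{cor:skeleton}
Let $F$ be closed of dimension $k\ge3$, and let $f\colon F\to N$ satisfy
$\Sc_F>(k-1)|df|^2$. Then $f$ is homotopic into the $(k-2)$--skeleton of $N$.
\end{cor}

\begin{proof}
We may assume that $F$ is connected. By compactness,
Theorem~\ref{thm:contract} applies with some $c>k-1$ and a constant $P=\eps$.
By \cite{O2,O3}, a complete connected $k$--manifold with $g'\succeq\eps/2$ maps
continuously to a $(k-2)$--dimensional complex with fibers of diameter at most
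$C_k/\sqrt\eps$. After subdivision, $f'$ sends the preimage of each star to a
set of diameter $O(\delta)$. Assign to each vertex a point of that set, extend
affinely in $\R^D$, and project to $N$. For small $\delta$ this gives a map
homotopic to $f'$ which factors through the complex.
\end{proof}

The identity map of $S^k$ shows that the coefficient $k-1$ is optimal.

\section{The construction of positive cycles}\label{sec:cycles}

Minimal hypersurfaces may be singular, so we need cycles which are not compact.

\begin{defn}
A \emph{$\lambda$--cycle} of dimension $d$ in a manifold $T$ is a complete
oriented $d$--manifold $(F,g)$, possibly empty, with a smooth map
$f\colon F\to T$ such that:
\begin{enumerate}
\item $g\succeq P$ for a proper function $P\ge\lambda$;
\item $f(F)$ has compact closure;
\item the set $\Omega$ of limits of $f$ along divergent sequences has Hausdorff
measure $\mathcal H^{d-1}(\Omega)=0$. For $d\le1$ this means $\Omega=\emptyset$.
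\end{enumerate}
\end{defn}

The compact set $\Omega$ has covering dimension at most $d-2$, so its \v Cech
cohomology vanishes in degrees $d-1$ and $d$. Hence every closed $d$--form
$\omega$ on $T$ is cohomologous to a form $\omega'$ vanishing near $\Omega$, and
\[
\la F,\omega\ra=\int_Ff^*\omega'
\]
depends only on the class of $\omega$. By Stokes' theorem, this number is
unchanged by homotopies of $f$ whose tracks shrink to points at infinity. For
$\lambda>0$, a $\lambda$--cycle of dimension $0$ is empty.

Let $\chi\colon\R\to[0,1]$ rise from $0$ to $1$, with $\chi'$ compactly
supported in $(-1,1)$.

\begin{lem}\label{lem:descent}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $F$ be
a $\lambda$--cycle of dimension $d\ge1$ in $T$, and let $y$ be a smooth
function on $T$ with $|d(y\circ f)|\le\delta$. Then some hypersurface
$\Sigma\subset F$, with a metric $g'\ge g|_\Sigma$ and the map $f|_\Sigma$, is
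a $(\lambda-\eps)$--cycle in $T'=\{|y|<1\}$, and
\[
\la\Sigma,\omega\ra=\la F,d\chi(y)\wedge\omega\ra
\]
for every closed $(d-1)$--form $\omega$ on $T'$.
\end{lem}

\begin{proof}
\emph{The hypersurface.} By Eilenberg's inequality there is $|y_0|<1/4$ such
that $\Omega_0=\Omega\cap\{y=y_0\}$ is $\mathcal H^{d-2}$--null (empty if
$d\le2$). Let $0<\rho\le1/2$ be a constant greater than $1/4$ on a large compact
set, and let it tend to $0$ at infinity with $|d\rho|\le\delta$. On the band
$|y\circ f-y_0|<\rho$ put
\[
h=\frac{8\delta}\rho\tan\frac{\pi(y\circ f-y_0)}{2\rho},
\qquad\text{so that}\qquad h^2-2|dh|\ge-\frac{64\delta^2}{\rho^2}.
\]
Choose $\mu$ with $S(g,\mu)\ge P-\eps/4$. If $\delta$ is small and $\rho$ decays
slowly, then $P_1=P-\eps/4-64\delta^2/\rho^2$ is proper and at least
$\lambda-\eps/2$. After multiplying $\rho$ by a generic constant near $1$, the
walls of the band are smooth.

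Since $h$ is infinite at the walls, the usual construction of $\mu$--bubbles
\cite{G3,CL}, carried out on an exhaustion of $F$, gives a set $F_-$ which
locally minimizes its $\mu$--perimeter plus $\int_{F_-}h\,d\mu$. It contains
the region below the band and misses the region above it, and its boundary
lies in the open band. Write $\partial F_-=\Sigma\cup\mathcal S$, where
$\Sigma$ is the regular part and $\mathcal S$ is the closed singular set. Let
$e=d-1$. Stability and the Gauss equation give, for the induced measure
$\mu_\Sigma$ and $\psi\in C_c^\infty(\Sigma)$,
\begin{equation}\label{eq:stable}
\int\big(2|d\psi|^2+S(g|_\Sigma,\mu_\Sigma)\psi^2\big)d\mu_\Sigma
\ge\int\big(S(g,\mu)+h^2-2|dh|\big)\psi^2d\mu_\Sigma
\ge\int P_1\psi^2d\mu_\Sigma .
\end{equation}
If $\mathcal S$ is empty, we take $g'=g|_\Sigma$. Otherwise $e\ge7$, and we must
make $\Sigma$ complete.

\emph{A potential of the singular set.} The set $\mathcal S$ has Hausdorff
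dimension at most $e-7$, and each compact part of it is covered by
$O(r^{13/2-e})$ balls of radius $r$; compare \cite{CN}. The second assertion
follows from the first. Indeed, use compactness of minimizers and upper
semicontinuity of their singular sets. They show that the singular points in
any sufficiently small ball of radius $r$ are covered by balls of radii
$r_i\in[r_0r,r/2]$ with $\sum r_i^{e-13/2}\le r^{e-13/2}$, where $r_0>0$ is
independent of the ball. Now iterate.

Let $a=e-9/4$. The mean curvature of $\Sigma$ is locally bounded in $F$. So the
ambient distance $r_x$ from a point $x\in\mathcal S$ satisfies on $\Sigma$,
near $x$,
\begin{equation}\label{eq:riesz}
\Delta_{\mu_\Sigma}r_x^{-a}\le-\tfrac a8\,r_x^{-a-2},
\end{equation}
locally uniformly in $x$. For a compact part of $\mathcal S$, sum the functions
$r^{a-4}r_x^{-a}$ over $r=2^{-l}$ and over the centers $x\in\mathcal S$ of the
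above covering of radius $r$. Cut all these functions off at one small distance
from their centers. The coefficients have finite sum, since level $r$
contributes $O(r^{1/4})$. Now add small multiples of these sums over a locally
finite family of compact parts covering $\mathcal S$, and add $1$. For any
$\eta>0$ we obtain a smooth function $\Gamma\ge1$ on $F\setminus\mathcal S$
such that $\Delta_{\mu_\Sigma}\Gamma\le\eta$ on $\Sigma$ and, with constants
that are uniform on compact subsets of $F$,
\[
\Gamma\ge C^{-1}\dist(\cdot,\mathcal S)^{-4},\qquad
|d\log\Gamma|\le C\dist(\cdot,\mathcal S)^{-1}.
\]
Moreover, $B=-\Delta_{\mu_\Sigma}\Gamma/2\Gamma$ tends to $+\infty$ at
$\mathcal S$. This follows from \eqref{eq:riesz}: near a singular point
$\Gamma$ is unbounded, while the centers outside any fixed ball about that
point make a bounded contribution.

Put $v=\frac12\log\Gamma$. Then
$-\Delta_{\mu_\Sigma}e^v/e^v=|d(v|_\Sigma)|^2+B$, which gives the Hardy
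inequality $\int|d\psi|^2d\mu_\Sigma\ge\int(|d(v|_\Sigma)|^2+B)\psi^2d\mu_\Sigma$.
Adding it to \eqref{eq:stable}, we get
\[
g|_\Sigma\succeq P_1+B+|d(v|_\Sigma)|^2 ,
\]
and $P_1+B$ is proper on $\Sigma$.

\emph{The complete metric.} Let $\eta'$ be a small multiple of $\eta$. On
$F\setminus\mathcal S$ take half of the largest $\eta'$--Lipschitz minorant of
$\min(1/4,\eta'/|dv|)$, and smooth it. This gives a function $\ell$ with
\[
0<\ell\le\tfrac14,\qquad |d\ell|\le\eta',\qquad \ell|dv|\le\eta',
\]
and locally $\ell\ge C^{-1}\dist(\cdot,\mathcal S)$. Let $\Xi$ be smooth and
nondecreasing on $[0,1)$, equal to $1$ on $[0,\frac12]$ and to $1/(1-t)$ near
$1$. On $\Sigma$ choose a measure realizing the last inequality up to $\eta$.
Apply Lemma~\ref{lem:solve} to $v|_\Sigma$, with the law $b=1$ and the pressure
\[
p=\eta\sinh w\;\Xi(\ell\cosh w).
\]
With differentials now taken on $\Sigma$, the solution $u=v+w$ satisfies
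$\cD(X)\ge p^2-2|d_xp|-2p_w|dv|$. Where $\ell\cosh w\le\frac12$, this equals
\[
\eta^2\sinh^2w-2\eta|dv|\cosh w\ge-\eta^2-|dv|^2 .
\]
Elsewhere $\cosh w\ge2$ and $|dv|\le2\eta'\cosh w$, so
\[
2|d_xp|+2p_w|dv|\le6\eta\eta'(\Xi+\Xi')\cosh^2w\le p^2 .
\]
Thus $g'=g|_\Sigma+du^2$ satisfies $g'\succeq P_1+B-\eta-\eta^2$. This function
is proper, and it is at least $\lambda-\eps$ for small $\eta$. Since
$u\ge v-\log(2/\ell)$ tends to $+\infty$ at $\mathcal S$, the metric $g'$ is
complete.

\emph{The homology class.} Because $\rho\to0$, the limit set of $f|_\Sigma$
lies in the compact $\mathcal H^{d-2}$--null set $\Omega_0\cup f(\mathcal S)$.
So $\Sigma$ is a $(\lambda-\eps)$--cycle in $T'$. The required identity depends
only on the class of $\omega$, and not on the choice of $\chi$. We may
therefore assume that $\omega$ vanishes near $\Omega_0\cup f(\mathcal S)$, and
that $\chi'$ is supported in a short interval about $y_0$ over which
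$\supp\omega$ misses $\Omega$. Then
$(\chi(y\circ f)-\mathbf 1_{F\setminus F_-})f^*\omega$ has compact support
disjoint from $\mathcal S$. Stokes' theorem gives the identity, for the
appropriate orientation of $\Sigma$.
\end{proof}

Let $\Theta$ be a $j$--form of integral $1$ on $S^j\subset\R^{j+1}$ which
vanishes near the base point $(1,0,\dots,0)$.

\begin{cor}\label{cor:fiber}
For all $\eps>0$ and $j\ge1$ there is $\delta>0$ with the following property.
Let $F$ be a $\lambda$--cycle of dimension $d\ge j$ in $T$, and let
$\varphi\colon T\to S^j$ be smooth with $\varphi\circ f$ $\delta$--Lipschitz.
Then some submanifold $F'\subset F$ of dimension $d-j$, with a metric
$g'\ge g|_{F'}$, is a $(\lambda-\eps)$--cycle in the complement $T'$ of the
preimage of the base point, and
\[
\la F',\omega\ra=\la F,\varphi^*\Theta\wedge\omega\ra
\]
for all closed $(d-j)$--forms $\omega$ on $T'$. In particular,
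$\la F,\varphi^*\Theta\ra=0$ if $d=j$ and $\lambda>\eps$.

The same holds, with $\la F,\cdot\ra=\int_F$, if $F=T$ is any complete oriented
manifold with $g\succeq\lambda$, and $\varphi$ equals the base point outside a
compact set.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:descent} successively to $y_i=2j\varphi_i$, for
$i=1,\dots,j$. The set where all $|y_i|<1$ is the preimage of two disjoint
neighborhoods of the poles $(0,\dots,0,\pm1)$. Keep the components of the final
cycle which lie over the northern one. There
$d\chi(y_1)\wedge\dots\wedge d\chi(y_j)$ is the pullback of a form of integral
$\pm1$. In the last case the first band is compact, and the first step is
proved as before with $\rho$ constant.
\end{proof}

\section{The main theorem}

To treat all fundamental groups we must contract exponentially many distance
functions at once. For this it is essential that the displacement below is
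$o(\log m)$.

\begin{lem}\label{lem:many}
Let $(F,g,\mu)$ have dimension $n$, and let $0<\eps\le1$. Let $f_i\ge0$ be
finitely many smooth functions with $|df_i|\le1$, such that each point lies in
at most $m$ of their supports, where $m\ge2$. Then for every $\delta>0$ there
are $g'\ge g$ and smooth $u_i\ge0$ with $\supp u_i\subset\supp f_i$ and
\[
|du_i|_{g'}\le\delta,\qquad |u_i-f_i|\le C(n,\eps)\sqrt{\log m},\qquad
S(g',\mu)\ge S(g,\mu)-\eps .
\]
\end{lem}

\begin{proof}
We first halve the Lipschitz constants. Let $0<\kappa,\eta\le\frac12$. Take a
law $b(s)$ with $b=\eta$ for $s\le\frac14$, $b=2$ for $s\ge\frac12$, and
$0\le s^2b'\le2$. For this law $|du|_{\hat g}\le\frac12$ always. Let $h(w)$ be
the odd solution of
\[
h'=\kappa wh+\tfrac12h^2+\eta .
\]
For $w\ge1$ we have $h\ge\frac12\eta e^{\kappa w^2/2}$. So $h$ blows up at some
$\rho\le3+\sqrt{2\kappa^{-1}\log(2/\eta)}$. Use the pressure
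\[
p=\kappa w\omega+h(w),\qquad \omega=\sqrt{|X|^2+\eta^2},
\]
and apply Lemma~\ref{lem:solve} to the functions $f_i$ in turn, stretching the
metric each time.

Consider one step, and omit the index. Where $s=0$ the weighted scalar
curvature does not decrease. Elsewhere $|X(\omega)|\le|X||\nu\vartheta|$, so
Lemma~\ref{lem:formula}(a) gives
\[
\cD(X)+Q\ge p^2-\kappa^2w^2|X|^2+2p_wX(w)
\ge2\kappa|X|wh+h^2+2(\kappa\omega+h')X(w).
\]
Outside $\supp f$ this is nonnegative. Inside, $X(w)\ge-|X|$, and the equation
for $h$ bounds it below by $2\kappa\omega X(w)-2\eta$. If $s\le\frac14$, then
$|X|\le\eta$. If $s>\frac14$, then $X(w)=|X|(s-\nu f)\ge-|X|(\nu f)^2$. In both
cases
\[
\cD(X)+Q\ge-2\kappa X(f)^2-4\eta .
\]
Now $X_i(f_i)^2\le|X_i|_g^2$ in the initial metric $g$, and
$\sum|X_i|_g^2\le n$ because $\sum X_i\otimes X_i\le g^{-1}$. The total loss is
therefore at most $2\kappa n+4m\eta$. To restore the supports, compose each
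solution with a smooth nondecreasing $1$--Lipschitz function which vanishes on
$(-\infty,\rho]$ and equals $t-2\rho$ for $t\ge3\rho$. The displacement is then
at most $3\rho$.

In round $l=0,1,\dots$, apply this to $2^l$ times the current functions, with
$\kappa=2^{-l}\eps/8n$ and $\eta=2^{-l}\eps/16m$. The losses add up to at most
$\eps$. The displacement in round $l$ is at most
$C(n,\eps)2^{-l/2}\sqrt{l+\log m}$. Stop when the Lipschitz constants are below
$\delta$.
\end{proof}

For the rest of the paper let $M$ be a closed $n$--manifold with $\sec_M\le1$
and $\Sc_M>k(k-1)$, where $1\le k<n$. Choose $0<\eps\le1$ with
$\Sc_M\ge k(k-1)+4\eps$. Let $(\widehat M,g)$ be an oriented covering of $M$.
We use the following theorem of Serre \cite{Se}. In a finite complex, every
rational cohomology class of odd degree $j$ has a nonzero multiple which is
pulled back from $S^j$.

\begin{lem}\label{lem:vanish}
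There are $R_0,\delta_1>0$, depending only on $M$, $k$ and $\eps$, with the
following property. Let $g'\ge g$ satisfy $g'\succeq k(k-1)+3\eps$, and let
$n-k\le j\le n$. Let $\varphi\colon(\widehat M,g')\to S^j$ be smooth,
$\delta_1$--Lipschitz, and equal to the base point outside a compact set $W$.
Then
\[
\int_{\widehat M}\varphi^*\Theta\wedge\omega=0
\]
for every closed $(n-j)$--form $\omega$ on the $R_0$--neighborhood of $W$ in
$(\widehat M,g)$.
\end{lem}

\begin{proof}
By Corollary~\ref{cor:fiber}, the integral equals $\la F,\omega\ra$ for a
$(k(k-1)+2\eps)$--cycle $F\subset W$ of dimension $d=n-j\le k$. Its inclusion
$f$ into $(\widehat M,g)$ is $1$--Lipschitz, so $|df|^2\le k$. Hence
Theorem~\ref{thm:contract} applies to the projection of $f$ to $N=M$, with
$c=k-1+\eps/k$ and $s_0=\sqrt k$. Let $R$ be its constant, and put $R_0=R+1$.
Choose a compact smooth domain $\overline T$ in the $R_0$--neighborhood of $W$
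whose interior $T$ contains the closed $R$--neighborhood. Lifting the homotopy,
we obtain for every $\delta>0$ an $\eps/2$--cycle in $T$ whose map is
$\delta$--Lipschitz and which has the same pairings as $F$.

If $d$ is odd, $H^d(\overline T;\R)$ is spanned by classes $\psi^*\Theta$ with
$\psi\colon\overline T\to S^d$ smooth. For each $\psi$ we may take $\delta$ so
small that Corollary~\ref{cor:fiber} gives $\la F,\psi^*\Theta\ra=0$. Thus
$\la F,\omega\ra=0$. If $d$ is even, multiply the cycle by a long circle and
apply the same argument in $\overline T\times S^1$.
\end{proof}

\begin{Main}
Let $M$ be a closed Riemannian $n$--manifold with $\sec_M\le1$ and
$\Sc_M>k(k-1)$, where $1\le k<n$. Then every connected orientable covering
$\widehat M$ of $M$, and in particular the universal covering, satisfies
\[
\dim^{\Q}_{\mc}\widehat M\le n-k-1 .
\]
\end{Main}

\begin{proof}
Choose a maximal $1$--separated set $\{z_i\}$ in $\widehat M$. By volume
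comparison, for $r\ge10$ each point lies in at most $m=e^{Cr}$ of the balls
$B(z_i,r)$. There are smooth $1$--Lipschitz functions $f_i\ge0$, supported in
$B(z_i,r)$, with $f_i\ge r/2$ on $\overline B(z_i,1)$. Fix $r>R_0$ so large that
\[
C(n,\eps)\sqrt{\log m}\le r/2-1
\]
for the constant of Lemma~\ref{lem:many}. We show that $b=4r$ has the required
property.

Let $A\subset\widehat M$ be compact, let $j\ge n-k$, and let
$\xi\in H^{j-1}(A;\Q)$ extend to $A_b$. It suffices to prove that its
coboundary $\partial\xi\in H^j_c(\widehat M\setminus A;\Q)$ vanishes, since
then $\xi$ extends to $\widehat M$. We may assume $j\le n$.

Keep the finitely many indices with $\dist(z_i,A)\le r+1$, and let $\cN$ be the
nerve of the corresponding balls $B(z_i,r)$. The affine map
$\iota\colon\cN\to L^\infty(\widehat M)$ sending the $i$th vertex to $z_i$ takes
values in $A_b$. Let $\xi'\in H^{j-1}(\cN;\Q)$ be the pullback of the extension
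of $\xi$. A nonzero multiple of the class
$\xi'\times[dt]\in H^j_c(\cN\times(0,1);\Q)$ is pulled back by a Lipschitz map
\[
\psi\colon\cN\times(0,1)\to S^j
\]
which equals the base point outside a compact set. For odd $j$ this is Serre's
theorem for the one-point compactification. For even $j$, apply that theorem
to $\xi'$ and suspend.

Now apply Lemma~\ref{lem:many}, with the Riemannian measure and a small
$\delta$. We obtain $g'\succeq k(k-1)+3\eps$ and functions $u_i$. The sum
$t=\sum u_i$ has compact support, and $t\ge1$ on the $r$--neighborhood of $A$.
On $\{t>0\}$ the functions $u_i/t$ define a map $\bar u$ to $\cN$, and
$\iota\bar u(x)$ lies within distance $r$ of $x$. Thus $\iota\bar u|_A$ is
homotopic in $A_b$ to the inclusion, and $\xi=\bar u^*\xi'|_A$. Consequently
$\pm\partial\xi$ is the extension by zero of $(\bar u,t)^*(\xi'\times[dt])$ from
$\{0<t<1\}$.

Extend $\varphi=\psi\circ(\bar u,t)$ to $\widehat M$ by the base point. Since
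$\cN$ and $\psi$ were chosen before $\delta$, its Lipschitz constant for $g'$ is
$O(\delta)$. For small $\delta$, and after smoothing $\varphi$,
Lemma~\ref{lem:vanish} applies with a compact set $W\subset\{0<t<1\}$. The
$R_0$--neighborhood of $W$ misses $A$. So $\varphi^*\Theta$ pairs trivially with
every closed $(n-j)$--form on $\widehat M\setminus A$. By Poincar\'e duality its
class in $H^j_c(\widehat M\setminus A;\R)$ is zero. This class is a nonzero
multiple of $\partial\xi$.
\end{proof}

Recall that a closed oriented $j$--manifold is \emph{enlargeable} if it has
coverings with arbitrarily contracting maps of nonzero degree to $S^j$,
constant outside a compact set \cite{GL}. We impose no spin condition. Tori and
all closed oriented nonpositively curved manifolds are enlargeable.

\begin{cor}
Let $M$ be as in the Main Theorem and orientable. Let $u\colon M\to Z$ be a map
to an enlargeable manifold of dimension $j\ge n-k$. Then $u^*$ vanishes on
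$H^j(Z;\Q)$. In particular, for no closed $Y^k$ does $Y\times T^{n-k}$ carry a
metric with $\sec\le1$ and $\Sc>k(k-1)$.
\end{cor}

\begin{proof}
We may assume that $u$ is smooth and $j\le n$. Pull back to $M$ a covering of
$Z$ with a sufficiently contracting map $\psi$ to $S^j$, and apply
Lemma~\ref{lem:vanish} with $g'=g$. For a closed form $\omega$ lifted from $M$,
the integral there equals $\deg\psi\cdot\int_Mu^*\Theta_Z\wedge\omega$, where
$\Theta_Z$ is a form of integral $1$ on $Z$. So $u^*\Theta_Z$ is exact. For the
last assertion pass to an orientable covering and project to the torus.
\end{proof}

\begin{rem}\label{rem:framed}
The product $S^k\times T^{n-k}$ shows that the threshold $k(k-1)$ cannot be
lowered. The product $S^{k+1}\times T^{n-k-1}$ shows that the bound $n-k-1$
cannot be improved.

Our argument shows that the fibers of large maps to spheres are rationally
null-homologous, but it says nothing about their framings. In Bolotov's
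example \cite{B} the obstruction to the falling of $\dim_{\mc}$ is precisely a
null-homologous circle which is not framed null-cobordant. So C2 for
$\dim_{\mc}$ does not follow formally from the Main Theorem.
\end{rem}

\noindent\textbf{Question.} Under the hypotheses of the Main Theorem, let
$\varphi\colon\widetilde M\to S^{n-k}$ be sufficiently contracting and constant
outside a compact set. Must $\varphi$ be stably null-homotopic with compact
support?

\begin{thebibliography}{BHHSZ}

\bibitem[BHHSZ]{BHHSZ} Y.~Bi, T.~Hao, S.~He, Y.~Shi, J.~Zhu, \emph{A proof for
the Riemannian positive mass theorem up to dimension 19}, preprint (2026).

\bibitem[B]{B} D.~V. Bolotov, \emph{Gromov's macroscopic dimension conjecture},
Algebr. Geom. Topol. 6 (2006), 1669--1676.

\bibitem[BHJ]{BHJ} S.~Brendle, S.~Hirsch, F.~Johne, \emph{A generalization of
Geroch's conjecture}, Comm. Pure Appl. Math. 77 (2024), 441--456.

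\bibitem[BW]{BW} S.~Brendle, Y.~Wang, \emph{A dimension descent scheme for the
positive mass theorem in arbitrary dimension}, preprint (2026).

\bibitem[CN]{CN} J.~Cheeger, A.~Naber, \emph{Quantitative stratification and the
regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66
(2013), 965--990.

\bibitem[CL]{CL} O.~Chodosh, C.~Li, \emph{Generalized soap bubbles and the
topology of manifolds with positive scalar curvature}, Ann. of Math. 199
(2024), 707--740.

\bibitem[D]{D} A.~Dranishnikov, \emph{On manifolds with macroscopically large
and small universal covers}, arXiv:2612.41366.

\bibitem[ES]{ES} J.~Eells, J.~H. Sampson, \emph{Harmonic mappings of Riemannian
manifolds}, Amer. J. Math. 86 (1964), 109--160.

\bibitem[FS]{FS} D.~Fischer-Colbrie, R.~Schoen, \emph{The structure of complete
stable minimal surfaces in 3-manifolds of nonnegative scalar curvature}, Comm.
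Pure Appl. Math. 33 (1980), 199--211.

\bibitem[GT]{GT} D.~Gilbarg, N.~S. Trudinger, \emph{Elliptic partial
differential equations of second order}, Springer, 2001.

\bibitem[G1]{G1} M.~Gromov, \emph{Positive curvature, macroscopic dimension,
spectral gaps and higher signatures}, in: Functional analysis on the eve of the
21st century, Vol.~II, Birkh\"auser, 1996, 1--213.

\bibitem[G2]{G2} M.~Gromov, \emph{Scalar curvature, injectivity radius and
immersions with small second fundamental forms}, arXiv:2203.14013.

\bibitem[G3]{G3} M.~Gromov, \emph{Four lectures on scalar curvature}, in:
Perspectives in scalar curvature, Vol.~1, World Scientific, 2023.

\bibitem[GL]{GL} M.~Gromov, H.~B. Lawson, \emph{Positive scalar curvature and
the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58
(1983), 83--196.

\bibitem[La]{La} M.~L. Labbi, \emph{On a stratification of positive scalar
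curvature compact manifolds}, arXiv:2301.05270.

\bibitem[Ll]{Ll} M.~Llarull, \emph{Sharp estimates and the Dirac operator},
Math. Ann. 310 (1998), 55--71.

\bibitem[M]{Mu} R.~M\"uller, \emph{Ricci flow coupled with harmonic map flow},
Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 101--142.

\bibitem[O1]{O1} OpenAI, \emph{Positive scalar curvature and uniform
codimension-two width}, preprint (2026), github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Spectral scalar curvature and uniform Urysohn
width}, preprint (2026), github.com/openai/math.

\bibitem[O3]{O3} OpenAI, \emph{Spectral scalar curvature and Urysohn width in
dimension three}, preprint (2026), github.com/openai/math.

\bibitem[SY]{SY} R.~Schoen, S.-T. Yau, \emph{On the structure of manifolds with
positive scalar curvature}, Manuscripta Math. 28 (1979), 159--183.

\bibitem[S]{Se} J.-P. Serre, \emph{Groupes d'homotopie et classes de groupes
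ab\'eliens}, Ann. of Math. 58 (1953), 258--294.

\bibitem[WWXZ]{WWXZ} G.~Wang, J.~Wang, Z.~Xie, B.~Zhu, \emph{Scalar-mean
rigidity theorem and Llarull's theorem for nonspin manifolds},
arXiv:2609.15907.

\bibitem[X]{X} K.~Xu, \emph{Dimension constraints in some problems involving
intermediate curvature}, Trans. Amer. Math. Soc. 378 (2025).

\end{thebibliography}

\end{document}
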